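\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks[1]

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Supercongruences for Calabi--Yau pencils]{Supercongruences of Rodriguez-Villegas Type for General Calabi--Yau Pencils}
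\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McCarthy proved that the truncated period of the quintic pencil, evaluated at the conifold point, is congruent modulo $p^3$ to a Fourier coefficient of a weight four newform. We extend this to pencils which need not be hypergeometric. A Hodge-theoretic invariant $r\le 3$ of the pencil yields three-term congruences modulo $p^{rs}$ for all $s\ge1$, at ordinary and non-ordinary primes alike. As an application we obtain two supercongruences modulo $p^3$ for the number of closed walks in $\Z^4$. We show that the modulus $p^3$ can fail when $r=2$, and give a criterion, in terms of central $L$-values, under which it is restored. For an arbitrary pencil the modulus $p^3$ is attained by a linear combination of truncations whose coefficients do not depend on $p$.
\end{abstract}

\maketitle

\section{Introduction}

A period of a family of varieties, cut off after $p$ terms, typically agrees modulo $p$ with a trace of Frobenius. Agreement modulo a higher power of $p$ is known as a \emph{supercongruence}. Rodriguez-Villegas \cite{R} found numerically that the modulus is $p^3$ at the conifold fibres of the fourteen hypergeometric families of Calabi--Yau threefolds. For the quintic this is the main theorem of McCarthy \cite{Mc}: if $p\neq5$ is prime, then
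\begin{equation}\label{for_Mc}
\sum_{n=0}^{p-1}\frac{(5n)!}{n!^5}\,5^{-5n}\equiv c(p)\pmod{p^3},
\end{equation}
where $f_{25}=\sum c(n)q^n=q+q^2+7q^3-7q^4+\dotsb$ is the newform of weight four and level $25$ attached to Schoen's quintic \cite{S}.

Two other cases are due to Kilbourn \cite{Ki} and to Fuselier and McCarthy \cite{FM}, and all fourteen were proved by Long, Tu, Yui and Zudilin \cite{LTYZ}. Zudilin \cite{Z} treated longer truncations modulo $p^3$. Roberts and Rodriguez-Villegas \cite{RRV} attributed the exponent $3$ to the gap in the Hodge numbers $(1,0,0,1)$ of the fibre, and conjectured congruences modulo $p^{3s}$ at ordinary primes.

All of this concerns hypergeometric series. For periods given by constant terms of powers of a Laurent polynomial, Dwork's congruences modulo $p^s$ were established by Samol and van Straten \cite{SvS} and by Mellit and Vlasenko \cite{MV}. Beukers and Vlasenko \cite{BV} developed a theory modulo $p^{2s}$ around excellent Frobenius lifts; see also \cite{Q}. Fu \cite{Fu} used it to derive determinantal congruences modulo $p^{2s}$ at ordinary fibres with a rank two factor. Our aim is to find what becomes of (\ref{for_Mc}) itself in a general family.

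By a \emph{pencil} we mean a smooth projective family $X\to U$ of geometrically connected threefolds with $h^{3,0}=1$, over a dense open subset $U$ of $\Gm=\operatorname{Spec}\Q[z^{\pm1}]$, with the following property. If $V\subset H^3_{dR}(X/U)$ is the subconnection generated by the holomorphic forms, then the monodromy of $V$ at $z=0$ is unipotent and has a Jordan block of size four. We place no restriction on $h^{2,1}$ or on the rank of $V$. A pencil has a canonical \emph{fundamental period}
\[
\varpi(z)=\sum_{n\geq0}a_nz^n\in1+z\Q[[z]],
\]
whose definition is recalled in Section 2.

We call $z_0\in\Q^*$ a \emph{modular point} if two conditions hold. First, the family extends projectively over $z_0$, with smooth total space and a fibre having at worst nodes. Second, if $Y$ is the blow-up of this fibre at its nodes, then $H^3_{\text{\'et}}(Y_{\overline\Q},\Q_\ell)$ contains, for every $\ell$, the representation $\rho_f$ of a fixed weight four newform $f=\sum c(n)q^n\in\Z[[q]]$. The second condition is automatic when $b_3(Y)=2$, and more generally when a finite group of automorphisms cuts out a piece of type $(3,0)+(0,3)$; this is a consequence of Serre's modularity conjecture, as explained in \cite{GY}. Put
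\[
S(m):=\sum_{n=0}^{m-1}a_nz_0^n .
\]
We exclude finitely many primes of bad reduction, and call the others \emph{good} (Definition \ref{def_good}).

\begin{question}\label{que}
Is $S(p)\equiv\pm c(p)\pmod{p^3}$ for every pencil, every modular point and every good prime $p$?
\end{question}

The answer is no. A second Hodge gap is involved, which belongs to the pencil as a whole. Let $\VV$ be the local system of $V$, and let $j$ denote the inclusion of $U$ in $\Gm$ or in $\PP^1$. Consider the mixed Hodge structures
\[
T:=H^1(\PP^1,j_*\VV)\ \subset\ E:=H^1(\Gm,j_*\VV).
\]
The \emph{depth} of the pencil is the largest integer $r\le3$ with $F^rE=E$. For many Picard--Fuchs operators it can be read off from the exponents at infinity (Proposition \ref{prop_order4}). The fourteen hypergeometric operators have depth three. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $z_0$ be a modular point of a pencil of depth $r$, and let $p$ be a good prime. There is a sign $\eps(p)$, determined by the degeneration at $z=0$, such that for all $m,s\geq1$,
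\begin{equation}\label{for_main}
S(mp^s)-\eps(p)\,c(p)\,S(mp^{s-1})+p^3S(mp^{s-2})\equiv0\pmod{p^{rs}},
\end{equation}
the last term being omitted when $s=1$. In particular $S(p)\equiv\eps(p)c(p)\pmod{p^r}$.
\end{theorem}

If $r\ge1$ and $p\nmid c(p)$, induction on $s$ shows that $S(p^s)/S(p^{s-1})$ is congruent modulo $p^{rs}$ to the unit root of $x^2-\eps(p)c(p)x+p^3$. This is the form of congruence proposed in \cite{RRV} for hypergeometric series. We work out three pencils completely.

\begin{theorem}\label{thm_ex}
Congruence \textup{(\ref{for_main})} holds with $\eps(p)=1$ in the following cases.

\noindent\textup{(1)} For $p\geq7$, with $r=3$, $a_n=(5n)!/n!^5$, $z_0=5^{-5}$ and $f=f_{25}$.

\noindent\textup{(2)} For $p\geq5$, with $r=3$ and
\[
a_n=\binom{2n}{n}\sum_{k=0}^n\binom nk^2\binom{2k}{k}\binom{2n-2k}{n-k},
\]
the number of closed walks of length $2n$ from the origin in $\Z^4$. Here either $z_0=\frac1{64}$ and $f=\eta(\tau)^2\eta(2\tau)^2\eta(3\tau)^2\eta(6\tau)^2$, or $z_0=\frac1{16}$ and $f=q+3q^3-18q^5+8q^7+\dotsb$ is the newform of level $12$.

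\noindent\textup{(3)} For $p\geq5$, with $r=2$, $a_n=\frac{(3n)!}{n!^3}\sum_{k}\binom nk^3$, $z_0=-\frac1{27}$ and $f$ the newform of this fibre. Here $7$ is a good prime and $S(7)\not\equiv\pm c(7)\pmod{7^3}$. However,
\begin{equation}\label{for_bicubic}
40\,S(p)+9\,S(2p)\equiv45\,c(p)\pmod{p^3}.
\end{equation}
\end{theorem}

Part (1) with $m=s=1$ is (\ref{for_Mc}) for $p\ge7$. The series in (2) is not hypergeometric, and (3) answers Question \ref{que}. When the depth is less than three, the modulus $p^3$ can be recovered in two ways. The first depends on the arithmetic of $f$.

\begin{theorem}\label{thm_L}
Let $z_0$ be a modular point of a pencil of depth two. Suppose that $V$ is the image of an idempotent algebraic correspondence, that $T$ maps onto $E/F^3E$, and that for every $\ell$ the Galois representation $T_\ell(2)$ is the sum of the Dirichlet characters $\chi_1,\dotsc,\chi_h$. If $L(f\otimes\chi_i,2)\neq0$ for all $i$, then for all but finitely many $p$ and all $m\geq1$,
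\[
S(mp)\equiv\eps(p)\,c(p)\,S(m)\pmod{p^3}.
\]
\end{theorem}

We do not prove a converse to Theorem \ref{thm_L}, nor a version modulo $p^{3s}$. The second way needs no hypothesis on the pencil.

\begin{theorem}\label{thm_weights}
For any modular point of any pencil there are $w_1,\dotsc,w_k\in\Q$ such that, for all but finitely many $p$,
\[
w_1S(p)+w_2S(2p)+\dotsb+w_kS(kp)\equiv\eps(p)\,c(p)\pmod{p^3}.
\]
\end{theorem}

The starting point is the classical argument of Igusa and Manin (see \cite{Kz}): the Hasse invariant is a polynomial of small degree which solves the Picard--Fuchs equation modulo $p$, and so is a truncated period. We carry this out modulo $p^{rs}$. Section 2 collects the Hodge theory and the facts about Frobenius structures that are needed. In Section 3 we lift the truncated periods to almost horizontal sections of $V$. Theorems \ref{thm_main}, \ref{thm_L} and \ref{thm_weights} are proved in Section 4, and Theorem \ref{thm_ex} in Section 5.

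\section{Preliminaries}

Fix a pencil and a modular point $z_0$. Shrink $U$ so that $z_0\notin U$, and put $\Sigma=\PP^1\setminus U$. For $b\in\Sigma$ let $U_b=U\cup\{b\}$, and let $t_b=z-b$, with $t_\infty=1/z$. The derivations $\partial=d/dz$ and $\theta=z\partial$ act on $H=H^3_{dR}(X/U)$ by the Gauss--Manin connection. We write $\pr{\cdot}{\cdot}$ for the cup product and $F^\bullet$ for the Hodge filtration.

\subsection{Hodge Theory}

\begin{lemma}\label{lem_irr}
The connection $V$ is absolutely irreducible. Over any extension of $\Q$, it is the only subconnection of $H$ of its rank whose monodromy at $0$ has a Jordan block of size four. It underlies a rational variation of Hodge structure, and $H=V\oplus V^\perp$.
\end{lemma}

\begin{proof}
By \cite{De}, $H_{\mathbb C}=\bigoplus V_i\otimes M_i$ as a complex variation, with the $V_i$ irreducible and pairwise non-isomorphic and the $M_i$ constant. The line $F^3$ lies in $V_i\otimes L$ for one $i$ and one line $L\subset M_i$. Hence $V_{\mathbb C}=V_i\otimes L$ is irreducible. This step uses only $h^{3,0}=1$.

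In a variation with $h$ consecutive Hodge types, local monodromies have Jordan blocks of size at most $h$ \cite{Sd}. So all four types occur in $V$. Its complement has only the types $(2,1)$ and $(1,2)$, and hence blocks of size at most two. Thus $V$ is an isotypic component, characterised by a property invariant under $\operatorname{Aut}(\mathbb C)$, and the remaining claims follow.
\end{proof}

Let $\cV$ be Deligne's extension of $V$ to $\PP^1$, whose residues have eigenvalues in $[0,1)$. Put $\cV'=\cV+\theta\cV$. This is a vector bundle which coincides with $\cV$ on $U\cup\{0,\infty\}$. Extend $F^\bullet$ to $\cV$ and $\cV'$ by saturation, and consider the filtered complex
\[
K=\bigl[\cV\xrightarrow{\ \theta\ }\cV'\bigr],\qquad F^iK=\bigl[F^i\cV\longrightarrow F^{i-1}\cV'\bigr],
\]
in degrees $0$ and $1$. The differential of $\gr^iK$ is $\cO$-linear. We call a complex \emph{acyclic} if its hypercohomology on $\PP^1$ vanishes.

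\begin{lemma}\label{lem_depth}
The hypercohomology of $\gr^iK$ is $\gr^i_FE$, in degree one. In particular $\gr^iK$ is acyclic for $i<r$, and $\gr^0\cV\cong\cO(-1)$ if $r\geq1$.
\end{lemma}

\begin{proof}
The logarithmic de Rham complex of $\cV$ computes $H^*(U,\VV)$ with its Hodge filtration, and its Hodge spectral sequence degenerates \cite{Zu}. This cohomology lies in degree one, by Lemma \ref{lem_irr}. Multiplication by $dz/z$ identifies $K$ with a subcomplex. The quotient is the sum, over $b\neq0,\infty$, of the cokernels of the residues at $b$. The induced map from $H^1(U,\VV)$ to this sum is a morphism of mixed Hodge structures with kernel $E$. It is onto because $H^2(\Gm,j_*\VV)=0$, so it is onto on graded pieces. This proves the first claim. Finally $\gr^0K=\gr^0\cV$, and $\cO(-1)$ is the only acyclic line bundle.
\end{proof}

Choose a holomorphic form $\omega$ such that $\pr{\omega}{\cdot}$ trivialises $\gr^0\cV$ over $\mathbb A^1$. It is unique up to a constant. Let $N_0$ be the residue at $0$. In the limit mixed Hodge structure \cite{Sd}, $\im N_0^3$ is a line of type $(0,0)$. So there is a unique horizontal $\gamma\in\cV\otimes\Q[[z]]$ with $\gamma(0)\in\im N_0^3$ and $\pr\omega\gamma(0)=1$. The fundamental period and its truncations are
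\[
\varpi:=\pr\omega\gamma=\sum_{n\ge0} a_nz^n,\qquad\varpi_m:=\sum_{n<m}a_nz^n.
\]

We write $M$ for the fibre of $\cV$ at $z_0$, $N$ for the residue there, and $\lambda=\pr{\omega(z_0)}{\cdot}$. By the Picard--Lefschetz formula $N^2=0$. Hence the cup product is non-degenerate on $M$, and $\ker N=(\im N)^\perp$.

\subsection{$p$-adic Preliminaries}
Let $A$ be the localisation of $\Z_p[z]$ at the prime ideal $(p)$.

\begin{defi}\label{def_good}
A prime $p\geq5$ is \emph{good} if the following hold. The integral models are denoted by the same letters as their generic fibres.

\noindent(G1) The closure of $\Sigma$ in $\PP^1_{\Z_p}$ is \'etale over $\Z_p$. The family has a flat projective model over $U_{z_0}$ which is smooth apart from nodes of the \'etale local form $z-z_0=x_1x_2+x_3x_4$.

\noindent(G2) $\cV$ and $\cV'$ extend to vector bundles on $\PP^1_{\Z_p}$, filtered by subbundles, with $\cV+\theta\cV\subset\cV'\subset\cV(\Sigma-0-\infty)$ and with $\gr^iK$ acyclic for $i<r$. For all $i$, the lattice $F^i\cV\otimes A$ is the intersection of $V$ with the image of $\HH^3(X_A,\Omega^{\geq i}_{X_A/A})$.

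\noindent(G3) The form $\omega$ is a section of $\cV$ over $U_{z_0}$ and trivialises $\gr^0\cV$ over $\mathbb A^1_{\Z_p}$. The vector $\gamma(0)$ is integral. For all $i$, $N(F^iM)=F^{i-1}M\cap N(M\otimes\Q)$.
\end{defi}

The last equality holds over $\Q$ because $N$ is a morphism of mixed Hodge structures. By Lemma \ref{lem_depth} and spreading out, all but finitely many primes are good.

From now on $p$ is good. Let $W$ be a finite unramified extension of $\Z_p$ which splits $\Sigma$, and let $\hU$, $\hU_b$ be the $p$-adic completions over $W$. Let $\sigma_b$ be the lift of absolute Frobenius to $\hU_b$ with $\sigma_b(t_b)=t_b^p$. Crystalline cohomology gives a horizontal $\sigma_b$-linear map $\phi_b$ on $H$ over $\hU$. These maps satisfy $\pr{\phi_bx}{\phi_by}=p^3\sigma_b\pr xy$ and Taylor's formula
\begin{equation}\label{for_Taylor}
\phi_b(x)=\sum_{k\geq0}\frac{(\sigma_bz-\sigma_{b'}z)^k}{k!}\,\phi_{b'}(\partial^kx).
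\end{equation}
Note that $\phi_0=\phi_\infty$, that $\theta\phi_0=p\phi_0\theta$, and that $\phi_0$ and $\phi_{z_0}$ are defined over $\Z_p$.

\begin{prop}\label{prop_Frob}
\textup{(1)} For $b\in\Sigma$ and $0\le i\le3$, $\phi_b$ maps $F^i\cV(\hU_b)$ into $p^i\cV(\hU_b)$.

\noindent\textup{(2)} We have $\gamma\in\cV\otimes\Z_p[[z]]$ and $\phi_0\gamma=\eps(p)\gamma$ with $\eps(p)=\pm1$. Modulo $p$, $\eps(p)$ is the value at $z=0$ of the Hasse invariant, that is, of Frobenius on $\gr^0\cV/p$ in the basis dual to $\omega$.

\noindent\textup{(3)} Let $\phi$ be the endomorphism of $M$ induced by $\phi_{z_0}$. It preserves $\ker N$, and for $x\in M$ with $Nx=0$,
\[
\lambda\bigl((\phi^2-c(p)\phi+p^3)x\bigr)=0,\qquad\lambda\bigl((\phi-c(p))x\bigr)\equiv0\pmod{p^3}.
\]
Moreover $\lambda$ does not vanish identically on $\ker N$.
\end{prop}

\begin{proof}
(1) The matrix of $\phi_b$ on $H$ is overconvergent \cite{Be}. By (G1) and Abhyankar's lemma, the eigenvalues of the local monodromies have order prime to $p$. We use the following bound \cite[Section 2]{KT}. Suppose that the connection matrix has a simple pole at $t=0$ and no other pole in the open unit disc, with exponents $e_i\in\Q\cap\Z_p$. Then the Laurent expansion of the Frobenius matrix for $t\mapsto t^p$ has no terms of degree less than $p\min e_i-\max e_i$. For Deligne's extension of $H$ this number exceeds $-1$. So $\phi_b$ is analytic on the whole generic fibre of $\hU_b$.

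By (\ref{for_Taylor}), the saturations of the spans of the $\phi_b(\cV)$ agree over $\hU$. They glue to an analytic, hence algebraic, subconnection on $\PP^1$. It has the rank of $V$ and a Jordan block of size four at $0$, so it equals $V$ by Lemma \ref{lem_irr}. Thus $\phi_b$ preserves $\cV(\hU_b)[1/p]$. Divisibility by $p^i$ can be tested at the generic point of the special fibre. There it follows from (G2) and Mazur's divisibility $\phi(F^i)\subset p^iH^3_{dR}$, valid for $i<p$ \cite{Ma}.

(2) On the fibre at $0$ we have $N_0\phi_0=p\phi_0N_0$, so $\phi_0$ preserves $\im N_0^3$. As $\phi_0\gamma$ is horizontal, it equals $\eps\gamma$ for a constant $\eps$, and $\eps\ne0$ by compatibility with the cup product. The form $\pr{N_0^3x}{y}$ is a non-zero multiple of $\pr{\gamma(0)}x\pr{\gamma(0)}y$. Applying $\phi_0$ to $x$ and $y$ multiplies the first by $p^6$ and the second by $p^6\eps^{-2}$. Hence $\eps=\pm1$.

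If $x$ is an integral section with $x(0)=\gamma(0)$, then $(\eps\phi_0)^kx\equiv\gamma\pmod{z^{p^k}}$. So $\gamma$ is integral. The last claim holds because $\gamma(0)$ is dual to $\omega(0)$.

(3) Substitute $z-z_0=u^2$ and blow up the nodes. The result is semistable. Its fibre at $u=0$ consists of $Y$ and of disjoint smooth quadric threefolds, each meeting $Y$ in a smooth quadric surface. The limit of $H$ at $z_0$, with its Frobenius, is the log crystalline cohomology of this fibre \cite{HK}. Quadrics have no odd cohomology, so the weight spectral sequence \cite{St}, \cite{Mo} identifies $\ker N/\im N$ (formed for all of $H$) with $H^3_{dR}(Y_{\Q_p})$. This identification respects $\phi$ and $F^\bullet$.

The vector $\omega_0=\omega(z_0)$ lies in $\ker N$, because $\im N$ has type $(1,1)$. It maps to a generator of $F^3H^3_{dR}(Y)$. In particular $\omega_0\notin\im N$, which is the last claim. Since $Y$ has good reduction, the crystalline comparison theorem \cite{Fa} and \cite{Sl} show that $\rho_f$ gives a $\phi$-stable plane containing $F^3$, with characteristic polynomial $x^2-c(p)x+p^3$. Therefore
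\[
(\phi^2-c(p)\phi+p^3)\,\omega_0\in\im N.
\]
Pairing with $\phi^2x$ gives the first identity. Pairing with $\phi x$ gives $\lambda((\phi-c(p))x)=-\pr{\phi\omega_0}{x}$. The cup product is integral on $M$ by (G2), and $\phi\omega_0\in p^3M$ by (1).
\end{proof}

\begin{cor}\label{cor_lift}
Let $1\le i\le3$ and $a\ge0$. If $x\in\cV(\hU)$ and $\theta x\in p^aF^{i-1}\cV$, then $\phi_bx\equiv\phi_{b'}x\pmod{p^{a+i}}$ for all $b,b'\in\Sigma$.
\end{cor}

\begin{proof}
For $k\geq1$, Griffiths transversality gives $\partial^kx\in p^aF^{i-k}\cV$. As $p\geq5$, the number $p^k/k!$ is divisible by $p^{\min(k,3)}$. Now apply Proposition \ref{prop_Frob} (1) to each term of (\ref{for_Taylor}).
\end{proof}

\section{Truncated Horizontal Sections}

In this section $r\geq1$ and $\eps=\eps(p)$. We first lift $\varpi_m$ to a section of $\cV/F^r\cV$, and then show that Frobenius carries the $m$-th lift to the $mp$-th.

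\begin{lemma}\label{lem_xm}
Let $m\geq1$ and let $R$ be a $\Z_p$-algebra. There is a unique section $x_m$ of $(\cV/F^r\cV)(m\infty)$ over $\PP^1_R$ such that
\[
\theta x_m\equiv0\pmod{F^{r-1}}\qquad\text{and}\qquad x_m\equiv\gamma\pmod{z^m}.
\]
It satisfies $\pr\omega{x_m}=\varpi_m$.
\end{lemma}

\begin{proof}
The complex $C=(K/F^rK)(m\infty)$ has the subcomplex $C'=z^m(K/F^rK)$. We have $\theta(z^mx)=z^m(\theta x+mx)$, and the term $mx$ does not contribute to the differential of $\gr^iK$. So the graded pieces of $C'$ are isomorphic to the $\gr^iK$ with $i<r$. They are acyclic complexes of vector bundles, and remain acyclic over $R$. Hence $\HH^0(C)\cong\HH^0(C/C')$.

The complex $C/C'$ is the reduction of $K/F^rK$ modulo $z^m$ at $0$, and $\gamma$ defines an element of its $\HH^0$. This gives existence and uniqueness. Since $\gr^0\cV\cong\cO(-1)$, the function $\pr\omega{x_m}$ is a polynomial of degree less than $m$. It is congruent to $\varpi$ modulo $z^m$, so it is $\varpi_m$.
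\end{proof}

\begin{prop}\label{prop_lm}
For $m\geq1$ there are sections $y_m$ of $(\cV/m^rF^r\cV)(m\infty)$ over $\PP^1_{\Z_p}$ such that

\noindent\textup{(1)} $y_m\equiv x_m\pmod{F^r}$ and $y_m\equiv\gamma\pmod{z^m}$;

\noindent\textup{(2)} $\theta y_m\equiv0\pmod{m^rF^{r-1}}$;

\noindent\textup{(3)} $y_{mp}\equiv\eps\,\phi_b(y_m)\pmod{(mp)^r}$ on $\hU_b$, for every $b\in\Sigma$.
\end{prop}

\begin{proof}
If $p\nmid m$, take $y_m=x_m$. Suppose that $y_m$ satisfies (1) and (2); we construct $y_{mp}$. Since $\Sigma$ is a relative Cartier divisor, congruences between sections of our bundles may be checked on $\hU$.

On the affine formal scheme $\hU_b$, lift $y_m$ to a section $y_{m,b}$ of $\cV(m\infty)$. By Proposition \ref{prop_Frob} (1), $\eps\phi_b(y_{m,b})$ is a section of $\cV(mp\infty)$, and modulo $(mp)^r$ it does not depend on the lift. By (2) and Corollary \ref{cor_lift}, these sections agree modulo $(mp)^r$ on $\hU$. They therefore glue to a global section $y$ of $(\cV/(mp)^r\cV)(mp\infty)$. It is defined over $\Z_p$, because its restriction to $\hU_0$ is.

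We have
\[
\theta\phi_0(y_{m,0})=p\,\phi_0(\theta y_{m,0})\in p\cdot m^rp^{r-1}\cV,
\]
so $\theta y=0$. Also $y\equiv\eps\phi_0\gamma=\gamma\pmod{z^{mp}}$. The uniqueness in Lemma \ref{lem_xm}, with $R=\Z_p/(mp)^r$, shows that $y$ and $x_{mp}$ agree modulo $F^r\cV+(mp)^r\cV$.

As $F^i\cV$ is a subbundle, $F^i\cV\cap(mp)^r\cV=(mp)^rF^i\cV$. For $i=r$ this shows that $y$ and $x_{mp}$ come from a unique section $y_{mp}$ of $(\cV/(mp)^rF^r\cV)(mp\infty)$, which satisfies (1) and (3). For $i=r-1$ it gives (2).
\end{proof}

\begin{cor}\label{cor_vm}
There are vectors $v_m\in M$, for $m\ge1$, with
\[
Nv_m=0,\qquad\lambda(v_m)=S(m),\qquad v_{mp}\equiv\eps\phi(v_m)\pmod{(mp)^r}.
\]
\end{cor}

\begin{proof}
Let $v_m\in M$ lift $y_m(z_0)$. By Proposition \ref{prop_lm} (2), $Nv_m\in m^rF^{r-1}M$. By (G3) we may change $v_m$ by an element of $m^rF^rM$ so that $Nv_m=0$. The other two properties follow from Lemma \ref{lem_xm} and Proposition \ref{prop_lm} (3).
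\end{proof}

\section{Congruences for General Pencils}

Throughout this section $c=c(p)$ and $\eps=\eps(p)$.

\begin{proof}[Proof of Theorem \ref{thm_main}]
We may assume that $r\geq1$. Corollary \ref{cor_vm} and Proposition \ref{prop_Frob} (3) give
\[
S(mp)\equiv\eps\lambda(\phi v_m)\equiv\eps c\,S(m)\pmod{p^r},
\]
which is the case $s=1$. For $s\geq2$ put $n=mp^{s-2}$. Proposition \ref{prop_Frob} (3) gives $p^3S(n)=-\lambda((\phi-c)\phi v_n)$. Also $S(np^2)\equiv\eps\lambda(\phi v_{np})\pmod{p^{rs}}$. Hence
\[
S(np^2)-\eps c\,S(np)+p^3S(n)\equiv\eps\,\lambda\bigl((\phi-c)(v_{np}-\eps\phi v_n)\bigr)\pmod{p^{rs}}.
\]
The vector $v_{np}-\eps\phi v_n$ lies in $p^{r(s-1)}M$ and is killed by $N$. By Proposition \ref{prop_Frob} (3), the right-hand side is divisible by $p^{r(s-1)+3}$, and so by $p^{rs}$.
\end{proof}

Next we compute the error modulo $p^3$ when $r=2$. Put
\[
\xi:=\omega\,\frac{dz}{z-z_0}.
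\]
If $x\in\cV(\hU_b)$ and $b\neq z_0$, then $\pr\xi x$ is regular at $b$. For $b=\infty$ this holds because $\gr^0\cV\cong\cO(-1)$.

By a \emph{cocycle} we mean a family $o=(u_b,\nu_b)_{b\in\Sigma}$ with $u_b\in F^2\cV(\hU)$ and $\nu_b\in F^1\cV'(\hU_b)$, such that
\[
u_0=0,\qquad\theta u_b\equiv \nu_b-\nu_0\pmod{F^2},\qquad \nu_{z_0}\in\cV(\hU_{z_0}).
\]
It has a \v{C}ech class in $\HH^1(\gr^2K)\otimes W$. Define
\begin{equation}\label{for_beta}
\Phi_b(o):=\phi_0(u_b)+\sum_{k\geq1}\frac{(\sigma_bz-z^p)^k}{k!}\,\phi_0\bigl(\partial^{k-1}(\nu_b/z)\bigr)
\end{equation}
and
\[
\beta(o):=\sum_{b\neq0}\Res_b\pr{\xi}{\Phi_b(o)}\in W/p^3.
\]

\begin{lemma}\label{lem_beta}
Let $r=2$ and let $p$ be good.

\noindent\textup{(1)} $\beta(o)$ depends only on the class of $o$.

\noindent\textup{(2)} Choose lifts $x_{m,b}\in\cV(m\infty)(\hU_b)$ of $x_m$ with $x_{m,0}\equiv\gamma\pmod{z^m}$ and $Nx_{m,z_0}(z_0)=0$. Then
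\[
u_b=z^{-m}(x_{m,b}-x_{m,0}),\qquad \nu_b=z^{-m}\theta x_{m,b}
\]
define a cocycle $o_m$, and $\beta(o_m)=z_0^{-mp}\bigl(c\,S(m)-\eps S(mp)\bigr)$.
\end{lemma}

\begin{proof}
(1) The estimates in the proof of Corollary \ref{cor_lift} show that $\beta$ depends only on $u_b$ modulo $F^3$ and $\nu_b$ modulo $F^2$. If the class of $o$ is zero, we may therefore compute with $u_b=g_b-g_0$ and $\nu_b=\theta g_b$, where $g_b\in F^2\cV(\hU_b)$. The condition on $\nu_{z_0}$ gives $Ng_{z_0}(z_0)\in F^2M$. By (G3) we can change $g_{z_0}$ by a section of $F^3\cV$ so that $Ng_{z_0}(z_0)=0$.

By (\ref{for_Taylor}), $\Phi_b=\phi_bg_b-\phi_0g_0$. The residue theorem gives $\beta=\lambda(\phi\, g_{z_0}(z_0))$. By Proposition \ref{prop_Frob} (3) this equals $c\,\lambda(g_{z_0}(z_0))$ in $W/p^3$, which is zero since $\lambda$ kills $F^1$.

(2) The lifts exist by (G3), and the cocycle conditions follow from Lemma \ref{lem_xm}. In (\ref{for_beta}), the terms in which a derivative falls on $z^{-m}$ are divisible by $p^3$, because $k\geq2$ and $\partial x_{m,b}\in F^1$. Hence
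\[
\Phi_b(o_m)\equiv z^{-mp}\bigl(\phi_bx_{m,b}-\phi_0x_{m,0}\bigr)\pmod{p^3}.
\]
The first term has a residue only for $b=z_0$, where it contributes $z_0^{-mp}c\,S(m)$ by Proposition \ref{prop_Frob} (3). We have $\phi_0x_{m,0}\equiv\eps\gamma\pmod{z^{mp}}$. So, by the residue theorem, the second term contributes
\[
\eps\Res_0\frac{\varpi(z)\,dz}{z^{mp}(z-z_0)}=-\eps z_0^{-mp}S(mp).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_L}]
By Lemma \ref{lem_beta}, it suffices to show that $\beta=0$ for all large $p$.

The correspondence makes $H^1(U,\VV)$ a subobject of $H^4(X)$ in each cohomology theory. There is an exact sequence
\[
0\longrightarrow T\longrightarrow H^1(U,\VV)\longrightarrow\bigoplus_{b\in\Sigma}\VV_{I_b}(-1)\longrightarrow0,
\]
where $\VV_{I_b}$ denotes the coinvariants of local monodromy. It is induced by the Gysin sequence of a compactification of $X$. For large $p$ its $p$-adic \'etale realisation is crystalline, and corresponds to its de Rham realisation \cite{Fa}.

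As in the proof of Proposition \ref{prop_Frob} (3), the summand at $z_0$ contains $\rho_f(-1)$. Let $B$ be the preimage of $\rho_f(-1)$. This extension of $\rho_f(-1)$ by $T_p$ has a class in
\[
\bigoplus_iH^1\bigl(\Q,\rho_f(2)\otimes\chi_i\bigr).
\]
The class is crystalline at $p$. At $\ell\neq p$ the local $H^0$ and $H^2$ vanish for reasons of weight, so the local $H^1$ vanishes too. Thus the class lies in the Bloch--Kato Selmer group. Kato \cite[Theorem 14.2]{Ka} proved that this group is zero when the central values $L(f\otimes\chi_i,2)$ are non-zero. (As $T_p(2)$ is self-dual, the $\chi_i$ are permuted by inversion.) Hence $B$ splits.

The class of $\xi$ lies in $F^4$, and its only non-zero residue is $\omega(z_0)$. So it belongs to $F^4D_{\rm cris}(B)$. Now $T$ is pure of weight four and $F^2T=T$, so $T$ has type $(2,2)$. Therefore $\xi$ lies in the summand $D_{\rm cris}(\rho_f(-1))$, and
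\[
(\phi^2-pc\,\phi+p^5)\,\xi=0 .
\]
Let $y\in F^2H^1_c(U,V)$ be a fixed rational class. Frobenius multiplies the Poincar\'e pairing by $p^4$, and $\pr\xi y=0$. Pairing the last equation with $\phi y$ gives $\pr\xi{\phi y}=-p^{-1}\pr{\phi\xi}y$. Mazur's divisibility, on a compactification of $X$ with normal crossings boundary, shows that $\phi\xi$ is divisible by $p^4$ for large $p$. Hence
\begin{equation}\label{for_van}
\pr\xi{\phi y}\equiv0\pmod{p^3}.
\end{equation}

The filtered space $H^1_c(U,V)$ is computed by the logarithmic de Rham complex of the extension of $V$ with exponents in $(0,1]$. This is a subcomplex of $K$. So $y$ is represented by a cocycle $o$ in our sense, for which $\theta u_b=\nu_b-\nu_0$ holds exactly. When Frobenius is computed with the local lifts $\sigma_b$, the sum in (\ref{for_beta}) is the Taylor homotopy between $\sigma_0$ and $\sigma_b$. Thus the $\Phi_b(o)$ are the \v{C}ech components of $\phi y$, and $\beta(o)=\pm\pr\xi{\phi y}=0$ by (\ref{for_van}).

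Finally, the image of $H^1_c(U,\VV)$ in $E$ is $T$, which maps onto $\gr_F^2E=\HH^1(\gr^2K)$. So the classes of finitely many such cocycles, chosen independently of $p$, span $\HH^1(\gr^2K)$ over $\Z_p$ for all large $p$. Lemma \ref{lem_beta} (1) now gives $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_weights}]
Rescale $z$ so that $z_0=1$. This changes neither $S(m)$ nor, for large $p$, the sign $\eps(p)$. Since $\lambda\ne0$ on $\ker N$, there is a horizontal $\delta\in\cV\otimes\Q[[z-1]]$ with $\lambda(\delta(1))=1$.

We claim that there are $w=\sum_{m=1}^kw_mz^{-m}\in\Q[z^{-1}]$ and a section $x$ of $\cV$ over $\PP^1_\Q\setminus\{0\}$ such that $x-w\gamma$ is regular at $0$ and
\[
x\equiv\delta\pmod{(z-1)^3},\qquad x\equiv0\pmod{t_b^3}\quad\text{for }b\in\Sigma\setminus\{0,1\}.
\]
Put $D=3(\Sigma-0)$. For a given $w$, the obstruction to finding $x$ lies in $H^1(\PP^1,\cV(-D))$, and it is an affine function of $w$. It is enough to show that the linear part is onto. If not, Serre duality gives a non-zero $\zeta\in H^0(\cV^\vee\otimes\Omega^1(D))$ with $\Res_0z^{-m}\pr\zeta\gamma=0$ for all $m\geq1$. Then $\pr\zeta\gamma=0$. But the rational sections of $V^\vee$ which kill $\gamma$ form a proper subconnection, and this is zero by Lemma \ref{lem_irr}. The claim follows.

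Let $p$ be so large that $x$ and $w$ are integral, and put
\[
G:=\eps\pr\omega{\phi_0x}\bmod p^3 .
\]
This is a regular function on $U$ over $\Z/p^3$. For finite $b\neq0$, (\ref{for_Taylor}) gives
\[
\phi_0x\equiv\sum_{i=0}^2\frac{(z^p-\sigma_bz)^i}{i!}\,\phi_b(\partial^ix)\pmod{p^3},
\]
and $x$, $\partial x$, $\partial^2x$ are regular at $b$. So $G$ is regular at $b$. Since $\partial x$ and $\partial^2x$ vanish at $1$, we also get $G(1)=\eps\lambda(\phi\,\delta(1))=\eps c$ in $\Z/p^3$.

At $\infty$ the section $\phi_0x$ vanishes to order at least $3p$, so $G(\infty)=0$ for large $p$. At $0$ the difference $G-w(z^p)\varpi(z)$ is regular. Hence $G$ is the polar part of $w(z^p)\varpi(z)$, namely $\sum_mw_mz^{-mp}\varpi_{mp}(z)$. Setting $z=1$ gives the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm_ex}}

We begin by computing the depth, and finding good primes, for a class of operators of order four.

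\begin{prop}\label{prop_order4}
Suppose that $V$ has rank four and that a non-zero holomorphic form $\omega$ is killed by
\[
\cL=\Delta\theta^4+2(\theta\Delta)\theta^3+P_2\theta^2+P_1\theta+P_0 .
\]
Here $\Delta\in1+z\Q[z]$ is squarefree of degree $e\ge1$, and the $P_i\in z\Q[z]$ have degree at most $e$. Let the coefficient of $z^e$ in $\cL$ be proportional to $\prod_{i=1}^4(\theta+\alpha_i)$, and suppose that
\[
e-2\le\alpha_1\le\alpha_2\le\alpha_3\le\alpha_4,\qquad e-1\le\alpha_4<e.
\]

\noindent\textup{(1)} We have $\pr\omega{\theta^3\omega}=\kappa/\Delta$ with $\kappa\in\Q^*$, and $\varpi$ is the solution of $\cL$ in $1+z\Q[[z]]$.

\noindent\textup{(2)} The depth is the number of $i\in\{2,3,4\}$ with $\alpha_i\geq e-1$.

\noindent\textup{(3)} A prime $p\geq5$ is good if \textup{(G1)} holds, $\cL$ is $p$-integral, $\omega$ is regular on $X_A$, and $\kappa\in\Z_p^*$.
\end{prop}

\begin{proof}
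Put $C=\pr\omega{\theta^3\omega}$. Differentiating $\pr\omega{\theta^2\omega}=0$ twice gives $C=-\pr{\theta\omega}{\theta^2\omega}$ and $2\theta C=\pr\omega{\theta^4\omega}=-2C\,\theta\Delta/\Delta$. So $C=\kappa/\Delta$. The Gram determinant of $\omega,\dotsc,\theta^3\omega$ is $C^4$, so $\kappa\ne0$.

We now give local bases $\eta_1,\dotsc,\eta_4$ of $\cV$ in which $\eta_1,\dotsc,\eta_{4-i}$ span $F^i$. At finite points with $\Delta\neq0$, including $z=0$, take $\eta_i=\theta^{i-1}\omega$.

At a zero $b$ of $\Delta$, put $t=t_b$. Up to a unit,
\[
\cL=t\partial^4+(2+tq_3)\partial^3+q_2\partial^2+q_1\partial+q_0
\]
with the $q_i$ regular at $b$. Take $(\eta_1,\dotsc,\eta_4)=(\omega,\partial\omega,t\partial^2\omega,\partial t\partial^2\omega)$. Then
\begin{gather*}
\partial\eta_1=\eta_2,\qquad\partial\eta_2=t^{-1}\eta_3,\qquad\partial\eta_3=\eta_4,\\
\partial\eta_4=-q_3\eta_4+(q_3-q_2)t^{-1}\eta_3-q_1\eta_2-q_0\eta_1 .
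\end{gather*}
The residue is nilpotent of rank one and sends $\eta_2$ to $\eta_3$. So this is a basis of $\cV$, and $\eta_1,\eta_2,t^{-1}\eta_3,\eta_4$ is a basis of $\cV'$. We see that the maps $\gr^i\cV\to\gr^{i-1}\cV'$, for $i=1,2$, are isomorphisms over $\mathbb A^1$. We also see that $\Delta\theta^3\omega$ generates $\gr^0\cV$ over $\mathbb A^1$. Thus $\omega$ is the form chosen in Section 2, and (1) follows.

At $\infty$ put $n_i=\lfloor\alpha_i\rfloor\in\{e-2,e-1\}$, $D_i=\prod_{k<i}(\theta+\alpha_k)$ and $\eta_i=z^{n_i}D_i\omega$. Then
\begin{align*}
\theta\eta_i&=(n_i-\alpha_i)\eta_i+z^{n_i-n_{i+1}}\eta_{i+1}\qquad(i\le3),\\
\theta\eta_4&=(n_4-\alpha_4)\eta_4+z^{e-1}D_5\omega .
\end{align*}
Since $\cL\omega=0$, the section $z^{e-1}D_5\omega$ is a combination of the $z^{e-2-n_i}\eta_i$ with coefficients regular at $\infty$. So the connection has a simple pole in this basis. The $\eta_i$ with $n_i=e-2$ span a subspace stable under the residue, and the residue is triangular on this subspace and on the quotient. Its eigenvalues are $\alpha_i-n_i\in[0,1)$. Hence we again have a basis of $\cV$.

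Comparing $\Delta\theta^3\omega$ with $\eta_4$ gives $\gr^0\cV\cong\cO(-1)$. For $i=1,2$, the map $\gr^i\cV\to\gr^{i-1}\cV'$ vanishes to order $n_{5-i}-n_{4-i}$ at $\infty$. Now (2) follows from Lemma \ref{lem_depth}.

Under the hypotheses of (3), the same bases define integral models, and the same formulas give the acyclicity in (G2) and the condition on $N$ in (G3). By Griffiths transversality $\theta^{3-i}\omega$ comes from $\HH^3(X_A,\Omega^{\geq i})$. The lattice $\cV\otimes A$ is self-dual because $\kappa$ is a unit, so it contains every integral class in $V$. This proves (G2). Finally $\gamma(0)=\kappa^{-1}(\theta^3\omega)(0)$ is integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ex}]
For parts (1), (2) and (3) take $(k,d)=(1,5)$, $(4,2)$ and $(2,3)$ respectively. Consider the threefold
\[
g:=\sum_{i=1}^k\sum_{j=1}^dx_{ij}=1\qquad\text{in the torus}\qquad\prod_{j=1}^dx_{ij}=z\quad(1\le i\le k).
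\]
The $x_{ij}$ with $j<d$ are four coordinates on this torus. The Newton polytope of $g$ has the origin as its only interior lattice point, and its proper faces are unimodular simplices. Let $X_z$ be the closure of the threefold in a smooth projective toric variety over $\Z$, whose fan refines the normal fan and is stable under the symmetric group $\mathfrak S_k$. Along the toric boundary, $X_z$ is smooth and transverse to the strata, for all $z\neq0$ and in every characteristic. The smooth fibres have $h^{3,0}=1$, with holomorphic form
\[
\omega=\Res\frac{1}{1-g}\prod_{i}\prod_{j<d}\frac{dx_{ij}}{x_{ij}} .
\]

\emph{Singular fibres.} A singular point has $x_{ij}=\zeta_i$ for all $j$, where $\zeta_i^d=z$ and $d\sum_i\zeta_i=1$. The Hessian of $g$ there, in logarithmic coordinates, is $d^k\prod_i\zeta_i^{d-1}$, and $z\,\partial g/\partial z=1/d$. So in characteristic prime to $2d$ the singularities are nodes and the total space is smooth. The nodes lie over the zeros of
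\[
\Delta=1-5^5z,\qquad(1-16z)(1-64z),\qquad(1+27z)(1-216z)
\]
respectively. For the primes in the theorem these zeros are distinct units modulo $p$. Hence (G1) holds.

\emph{The operators.} Integration over the compact torus gives the period $\sum a_nz^n$ with
\[
a_n=\sum_{n_1+\dotsb+n_k=n}\frac{(dn)!}{(n_1!\dotsm n_k!)^d}.
\]
These are the three sequences in the theorem. The period is killed by the following operators, respectively (see \cite{BvS}):
\begin{gather*}
\theta^4-5z(5\theta+1)(5\theta+2)(5\theta+3)(5\theta+4),\\
\theta^4-4z(2\theta+1)^2(5\theta^2+5\theta+2)+256z^2(\theta+1)^2(2\theta+1)(2\theta+3),\\
\theta^4-3z(3\theta+1)(3\theta+2)(7\theta^2+7\theta+2)-72z^2(3\theta+1)(3\theta+2)(3\theta+4)(3\theta+5).
\end{gather*}
Since $V$ is irreducible, the operator kills $\omega$. Each operator has the shape required in Proposition \ref{prop_order4}, with
\[
(\alpha_i)=\bigl(\tfrac15,\tfrac25,\tfrac35,\tfrac45\bigr),\qquad\bigl(\tfrac12,1,1,\tfrac32\bigr),\qquad\bigl(\tfrac13,\tfrac23,\tfrac43,\tfrac53\bigr).
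\]

As in that proposition, $\pr{\theta\omega}{\theta^2\omega}=-\kappa/\Delta$ for a constant $\kappa$. We find $\kappa$ at $z_1=(kd)^{-d}$, where there is a single node, with Hessian $h=d^k(kd)^{-4}$. Put $u=\log(z/z_1)$. The corresponding critical value of $g$ is $\exp(u/d)$. So the period of $\omega$ on the vanishing sphere is $\pm4\pi^2u/(d\sqrt h)+O(u^2)$. The algebraic cup product is $\pm(2\pi i)^{-3}$ times the topological one, and the Picard--Lefschetz formula gives
\[
\pr{\theta\omega}{\theta^2\omega}\sim\pm\frac{1}{d^2h\,u}\qquad(u\to0).
\]
Therefore $\kappa=\pm(\theta\Delta)(z_1)/(d^2h)$, which is $\pm5$, $\pm48$ and $\pm18$ respectively.

In particular $V$ has rank four, and the indicial polynomial $\theta^4$ at $0$ shows that we have a pencil. By Proposition \ref{prop_order4} the depths are $3$, $3$ and $2$, and all the stated primes are good. The Hasse invariant is the constant term of $(1-g)^{p-1}$ as a Laurent polynomial in the coordinates. Its value at $z=0$ is $1$, so $\eps(p)=1$.

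\emph{The newforms.} The boundary divisors of $X_z$ are rational surfaces. So $H^3(X_z)$ is the weight three part of the cohomology of the affine hypersurface. By \cite{Ba}, $H^{2,1}$ is spanned by the $k$ classes obtained from $\omega$ on replacing $1/(1-g)$ by $x_{i1}/(1-g)^2$. Hence $V$ is the $\mathfrak S_k$-isotypic component containing $\omega$. Since $N$ has rank one on $V$, the corresponding component of $H^3(Y)$ has rank two and type $(3,0)+(0,3)$. So each zero of $\Delta$ is a modular point.

A dominant rational map between threefolds with $h^{3,0}=1$ gives correspondences in both directions which are non-zero on holomorphic forms. So $\rho_f$ occurs in $H^3$ of any such threefold related to $Y$ by a dominant rational map over $\Q$. In case (1), Schoen's quintic $\sum y_j^5=5\prod y_j$ maps onto the fibre by $x_{1j}=y_j^5/(5\prod_l y_l)$. Thus $f=f_{25}$ by \cite{S}.

In case (2), the functions $y_i=(x_{i1}+x_{i2})/(2\sqrt{z_0})$ give a dominant map to the double octic
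\[
v^2=\prod_{i=1}^4(y_i^2-1),\qquad y_1+y_2+y_3+y_4=\frac1{2\sqrt{z_0}} .
\]
For $z_0=\frac1{16}$ this is the rigid arrangement $84^a$ of Cynk and Meyer \cite{CM1}, whose newform is the stated one of level $12$. For $z_0=\frac1{64}$, in the homogeneous coordinates $X_i=y_i+1$, it is the double cover given by $\prod_iX_i(X_1+X_2+X_3+X_4-4X_i)$. This is arrangement $287$ of \cite{CM2}. The constituents of its $H^3$ are the representation of the weight four newform of level $6$ and Tate twists of representations of weight two forms. This identifies $f$, and Theorem \ref{thm_main} gives (\ref{for_main}) in all cases.

\emph{The remaining claims in} (3). Modulo $343$ we have $z_0\equiv127$ and
\[
(a_0,\dotsc,a_6)\equiv(1,12,214,98,21,147,49).
\]
This gives $S(7)\equiv73$. Deligne's bound gives $|c(7)|\le37$, so $S(7)\not\equiv\pm c(7)$.

For (\ref{for_bicubic}) we use Lemma \ref{lem_beta}. Let $\tilde x$ be the section of $V$ with $\pr{\theta^i\omega}{\tilde x}=\theta^i\varpi_m$ for $0\le i\le3$. It lifts $x_m$, and $\theta\tilde x\in F^3$. Pairing with the bases in the proof of Proposition \ref{prop_order4} shows that we may take $x_{m,b}=\tilde x$ for all finite $b$.

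The group $\HH^1(\gr^2K)$ is the cokernel of $\gr^2\cV\to\gr^1\cV'$, which is free of rank one and supported at $\infty$. So the class of $o_m$ is determined by the simple pole of $u_\infty$ in $\gr^2\cV$. All exponents of $\cV$ at $\infty$ are positive, so the cup product on $\cV$ vanishes there. Hence the coefficient of this pole is a fixed multiple of
\[
\pr{\eta_3}{u_\infty}(\infty)=-\bigl(z^{1-m}D_3\varpi_m\bigr)(\infty)=-\bigl(m-\tfrac23\bigr)\bigl(m-\tfrac13\bigr)a_{m-1}.
\]
Thus the class of $o_2$ is $120$ times that of $o_1$, and $\beta(o_2)=120\,\beta(o_1)$. Since $S(p)\equiv c(p)\pmod{p^2}$ and $z_0^p\equiv z_0\pmod p$, this says
\[
S(2p)-c(p)(1+12z_0)\equiv120z_0\bigl(S(p)-c(p)\bigr)\pmod{p^3}.
\]
Putting $z_0=-\frac1{27}$ gives (\ref{for_bicubic}).
\end{proof}

We close with a comment on the range of Theorem \ref{thm_L}. In Proposition \ref{prop_order4}, suppose that $e=2$, $\alpha_1>0$ and $\alpha_2<1<\alpha_3$. Then the depth is two and $\gr_F^2E$ has dimension one. The Euler--Poincar\'e formula gives $\dim T=3+1+1+4-8=1$. So the hypothesis that $T$ maps onto $E/F^3E$ holds for all such operators, and only one $L$-value is involved.

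One operator of this shape has $a_n=\binom{2n}n^2\sum_k\binom nk^3$. At $z_0=-\frac1{16}$ and for $p=5,7,11$, the sum $S(p)$ is congruent modulo $p^3$ to $-2$, $24$ and $-44$. These are the coefficients of $\eta(2\tau)^4\eta(4\tau)^4$, whose central value is non-zero. We record this only as a numerical observation, since we have not verified the other hypotheses of Theorem \ref{thm_L} for this example.

\end{document}
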